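# The exact range of the Hochschild–Kostant–Rosenberg decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yekutieli proved that the Hochschild complex of a smooth scheme of relative dimension $n$ decomposes when $n!$ is invertible in the base ring. We show that it decomposes for all such schemes if and only if $(n-1)!$ is invertible. In characteristic $p$ we construct smooth projective varieties of dimension $p+1$ for which the decomposition fails even on the level of dimensions, both for Hochschild homology and for Hochschild cohomology. This dimension is optimal; the previous counterexamples had dimension $2p$. For every power $q>1$ of $p$, the least dimension in which the HKR differential $d_q$ can be nonzero is $q+1$.

## 1. Introduction

Let $\mathbb K$ be a noetherian commutative ring. Smooth schemes are assumed separated, of finite type and of pure relative dimension. For a smooth $\mathbb K$-scheme $X$ with diagonal $\Delta:X\to X^2$, put
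$$\mathcal C_X=L\Delta^*\Delta_*\mathcal O_X .$$
The Hochschild–Kostant–Rosenberg (HKR) theorem gives $\mathcal H^{-j}\mathcal C_X=\Omega^j_X$. The decomposition problem asks whether $\mathcal C_X\cong\bigoplus_j\Omega^j_X[j]$. In its dual form, it asks for isomorphisms
$$R\mathcal Hom_{\mathcal O_{X^2}}(\mathcal O_X,\mathcal M)\cong\bigoplus_j\Big(\bigwedge\nolimits^j\mathcal T_X\otimes\mathcal M\Big)[-j]\tag{1}$$
in $\mathsf D(\operatorname{Mod}\mathcal O_{X^2})$, for $\mathcal O_X$-modules $\mathcal M$.

The canonical filtration of $\mathcal C_X$ gives the *HKR spectral sequence*
$$E_2=H^s(X,\Omega^j_X)\Longrightarrow HH_{j-s}(X),$$
in which $d_r$ sends position $(s,j)$ to $(s+r,\,j+r-1)$. For $X$ projective over a field, this spectral sequence and the one for the dual complex $\mathcal C_X^\vee$ give
$$\dim HH_i(X)\le\sum_{j-s=i}h^s(X,\Omega^j_X),\tag{2}$$
$$\dim HH^i(X)\le\sum_{j+s=i}h^s\Big(X,\bigwedge\nolimits^j\mathcal T_X\Big).\tag{3}$$
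Both are equalities if $\mathcal C_X$ decomposes.

### Previously known results

- Yekutieli [Ye] proved (1) when $n!$ is invertible, where $n$ is the relative dimension. He asked in what other circumstances there is a decomposition.
- Antieau and Vezzosi [AV] proved the decomposition in characteristic $p$ for smoothly compactifiable $X$ of dimension at most $p$.
- Antieau, Bhatt and Mathew [ABM] constructed a smooth projective scheme of dimension $2p$ in characteristic $p$ with $d_p\ne0$.
- Mundinger [Mu] proved that $d_r=0$ for $r<p$, and gave a formula for $d_p$ when $X$ lifts to $W_2(k)$.

These results leave open the dimensions $p+1,\dots,2p-1$. I know of no earlier counterexample in this range.

### New results

**Theorem A.** *For $n\ge1$ the following are equivalent.*

(a) *$(n-1)!$ is invertible in $\mathbb K$.*

(b) *$\mathcal C_X\cong\bigoplus_j\Omega_X^j[j]$ for every smooth $\mathbb K$-scheme $X$ of relative dimension $n$.*

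(c) *For every such $X$ there is an isomorphism (1), functorial in $\mathcal M$.*

(d) *For every prime $p\le n-1$, there is an isomorphism (1) with $\mathcal M=\mathcal O_X$ for the projective bundle $X=\mathbb P(\mathcal O\oplus\mathcal O(p))$ over $\mathbb P^{n-1}_{\mathbb K}$.*

So the decomposition already fails for a toric Fano variety of dimension $p+1$. The next two theorems give failures that are visible in global cohomology. In them, $k$ is an algebraically closed field of characteristic $p>0$.

**Theorem B.** *Let $q=p^e$ with $e\ge1$. There is a smooth projective variety over $k$ of dimension $q+1$, with a smooth projective lift to $W(k)$, whose HKR differential $d_q$ is nonzero. On smooth $k$-schemes of dimension at most $q$ one has $d_q=0$.*

**Theorem C.** *There is a smooth projective variety over $k$ of dimension $p+1$ for which (3) is strict. One can take $i=p$ if $p$ is odd, and $i=4$ if $p=2$.*

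**Corollary D.** *Each of the following holds for all smooth projective $n$-dimensional varieties over $k$ if and only if $n\le p$: the decomposition of $\mathcal C_X$; equality in (2) for all $i$; equality in (3) for all $i$.*

*Proof.* For $n\le p$ use Theorem A. For $n=p+1$ use Theorems B and C. For larger $n$, multiply these examples by a projective space. By the Künneth formula, each side of (2) and (3), summed over $i$, is multiplicative in $X$. So strict inequality persists. ∎

The implication (a)⇒(b) is a modest extension of [AV], and the idea of using duality comes from there. The main new content is the sharpness statements.

We use a mechanism found in [ABM]: if $L^p$ is trivial, then $c_1(L)^p\in H^p(\Omega^p)$ is a boundary. In [ABM] this class is shown to be nonzero by a weak Lefschetz theorem, which requires dimension $2p$. We instead construct a $(p+1)$-fold on which the zero-cycle $c_1(L)^{p+1}$ has nonzero image in the Picard group of an elliptic curve, and deduce the nonvanishing from this.

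## 2. The Hochschild complex

Let $X$ be smooth over $\mathbb K$ of relative dimension $n$, and put $\omega_X=\Omega^n_X$. Let $C_m$ be the sheaf associated with $V\mapsto\mathcal O(V)^{\otimes_{\mathbb K}(m+1)}$. With the Hochschild faces and degeneracies, $C_\bullet$ is a simplicial sheaf of commutative algebras over its zeroth factor $\mathcal O_X$. Its chain complex represents $\mathcal C_X$ [Ye, §3].

The HKR isomorphism sends $da_1\wedge\dots\wedge da_j$ to the shuffle product of the cycles $1\otimes a_i-a_i\otimes1$. The chain map
$$\pi_j:\mathcal C_X\to\Omega^j_X[j],\qquad a_0\otimes\dots\otimes a_j\mapsto a_0\,da_1\wedge\dots\wedge da_j,$$
induces multiplication by $j!$ on $\mathcal H^{-j}$ [Lo, 1.3.16 and 3.4.4]. Adjunction gives
$$R\mathcal Hom_{\mathcal O_{X^2}}(\mathcal O_X,\mathcal M)\cong\Delta_*R\mathcal Hom_{\mathcal O_X}(\mathcal C_X,\mathcal M).\tag{4}$$

**Lemma 2.1.** *There is a morphism $\mathcal C_X\to\omega_X[n]$ inducing an isomorphism on $\mathcal H^{-n}$. No HKR differential leaves the row $j=0$ or enters the row $j=n$. In particular, $d_r=0$ for $r\ge n$.*

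*Proof.* The diagonal is a regular immersion with normal bundle $\mathcal T_X$. So $\Delta_*\mathcal O_X$ is perfect, with dual $\Delta_*\omega_X^{-1}[-n]$ [Ha, III.7]. Pulling back gives the standard self-duality
$$\mathcal C_X^\vee\cong\mathcal C_X\otimes\omega_X^{-1}[-n].$$
The unit $\mathcal O_X\to\mathcal C_X$ is an isomorphism on $\mathcal H^0$. So is its dual $\mathcal C_X^\vee\to\mathcal O_X$, because $\mathcal C_X$ is locally the sum of its shifted, locally free cohomology sheaves. Tensoring this dual with $\omega_X[n]$ gives the required morphism.

The unit and this morphism split off the rows $0$ and $n$. A nonzero $d_r$ starting in row $j$ therefore needs $j\ge1$ and $j+r-1\le n-1$. ∎

Let $I\subset C_\bullet$ be the kernel of the multiplication map to $\mathcal O_X$. The next lemma goes back to Quillen [Qu].

**Lemma 2.2.** *The inclusion $I^j\to\mathcal C_X$ identifies $I^j$ with $\tau^{\le-j}\mathcal C_X$ in the derived category. Under the resulting isomorphisms $I^j/I^{j+1}\cong\Omega^j_X[j]$, multiplication induces the wedge product.*

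*Proof.* By smoothness, $\operatorname{gr}_IC_m=(\operatorname{Sym}\Omega^1_X)^{\otimes m}$, with tensor products over $\mathcal O_X$. The faces are those of the bar construction of the augmented algebra $\operatorname{Sym}\Omega_X^1$. By the Koszul resolution, its homology algebra is $\bigwedge\Omega^1_X$. Thus $I^j/I^{j+1}$ has homology only in degree $j$, equal to $\Omega^j_X$.

It follows that $C_\bullet/I^j$ has homology $\Omega^i_X$ in each degree $i<j$, and none in other degrees. The HKR cycles of degree $i$ lie in $I^i$ and map to the corresponding forms in $I^i/I^{i+1}$. Hence $C_\bullet\to C_\bullet/I^j$ is an isomorphism on homology in degrees $<j$. ∎

So the $I$-adic filtration computes the HKR spectral sequence, and this spectral sequence is multiplicative.

Now let $X$ be smooth over a field of characteristic $p$, and let $q=p^e>1$. Let $L$ be a line bundle with a trivialization $L^q\cong\mathcal O_X$. Choose frames $e_i$ of $L$ on an open cover $(V_i)$, and put $f_i=e_i^q\in\mathcal O(V_i)^\times$. Define
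$$c=[d\log(e_j/e_i)]\in H^1(X,\Omega_X^1),\qquad \theta=d\log f_i\in H^0(X,\Omega^1_X).\tag{5}$$
The class $c$ is the Hodge Chern class of $L$. The forms $d\log f_i$ glue because $f_j/f_i$ is a $q$th power. For $q=p$, part (i) below is the calculation for $B\mu_p$ in [ABM].

**Proposition 2.3.**

(i) *The class $c$ is a permanent cycle. One has $d_r\theta=0$ for $r<q$, and $d_q\theta=\pm c^q$ in $E_q$.*

(ii) *If $\sigma:\Omega_X^q\to\mathcal O_X$ is induced on $\mathcal H^{-q}$ by a morphism $\mathcal C_X\to\mathcal O_X[q]$, then $\sigma(c^q)=0$ in $H^q(X,\mathcal O_X)$.*

*Proof.* For frames $\epsilon_0,\dots,\epsilon_m$ of a line bundle on an open set, put
$$\eta(\epsilon_0,\dots,\epsilon_m)=\frac{\epsilon_0}{\epsilon_m}\otimes\frac{\epsilon_1}{\epsilon_0}\otimes\dots\otimes\frac{\epsilon_m}{\epsilon_{m-1}}\in1+I_m .$$
This is the Dennis trace cocycle. Faces omit an argument, and degeneracies repeat one.

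Let $\mathcal P_\bullet\to\mathbb Z_X$ be the simplicial Čech resolution. Its term $\mathcal P_m$ is the sum, over tuples $\mathbf i=(i_0,\dots,i_m)$, of the sheaves $\mathbb Z$ on $V_{i_0}\cap\dots\cap V_{i_m}$, extended by zero. Put
$$\gamma(\mathbf i)=\eta(e_{i_0},\dots,e_{i_m})-1 .$$
This defines a simplicial map $\gamma:\mathcal P\to I$, hence a class in $\mathbb H^0(X,I)$. Its image in $\mathbb H^0(X,I/I^2)=H^1(X,\Omega^1_X)$ is $\pm c$. So $c$ is a permanent cycle.

The assignment $\mathbf i\mapsto\gamma(\mathbf i)^q$ defines a simplicial map $\gamma^q:\mathcal P\to I^q$. By the Eilenberg–Zilber theorem, termwise products represent cup products. Hence $[\gamma^q]\in\mathbb H^0(X,I^q)$ maps to $\pm c^q\in H^q(X,\Omega^q_X)$.

Since the characteristic is $p$, we have $\gamma(\mathbf i)^q=\eta(f_{i_0},\dots,f_{i_m})-1$. Define
$$z(\mathbf i)=\eta(1,f_{i_0},\dots,f_{i_m})-1\in I_{m+1}.$$
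The description of the faces gives $\partial z+z\partial=\gamma^q$. Thus $z$ defines a class in $\mathbb H^{-1}(X,I/I^q)$ whose boundary in $\mathbb H^0(X,I^q)$ is $\pm[\gamma^q]$. Its image in $\mathbb H^{-1}(X,I/I^2)=H^0(X,\Omega^1_X)$ is $\theta$, because $z(i)=f_i^{-1}\otimes f_i-1\otimes1$. This proves (i).

The homotopy $z$ also shows that $[\gamma^q]$ maps to zero in $\mathbb H^0(X,\mathcal C_X)$. In (ii), the composite $I^q\to\mathcal C_X\to\mathcal O_X[q]$ is determined by its effect on $\mathcal H^{-q}$, since $I^q$ has cohomology only in degrees $\le-q$. It therefore equals $I^q\to\Omega^q_X[q]\xrightarrow{\sigma}\mathcal O_X[q]$. Evaluating on $[\gamma^q]$ proves (ii). ∎

## 3. Projective line bundles

Let $S$ be smooth over a field of characteristic $p$, and let $A$ be a line bundle on $S$. Let $\rho:X=\mathbb P(\mathcal O\oplus A^p)\to S$, and let $U\subset X$ be the complement of the two standard sections. We use three facts.

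1. $U\to S$ is a $\mathbb G_m$-torsor trivializing $A^p$. So $L=\rho^*A|_U$ satisfies $L^p\cong\mathcal O_U$.
2. $U\to S$ is affine, and $\mathcal O_S$ is a direct summand of the direct image of $\mathcal O_U$. So $H^*(S,\mathcal F)\to H^*(U,\rho^*\mathcal F)$ is injective for every vector bundle $\mathcal F$.
3. The inclusion $\rho^*\Omega_S^1\to\Omega^1_X$ has a retraction. Indeed, local fibre coordinates satisfy $t_i=g_{ij}^pt_j$, so $dt_i=g_{ij}^p\,dt_j$. The splittings given by the local product structures therefore agree on overlaps.

### Proof of Theorem A

(a)⇒(b). Combine the maps $\pi_j$ for $j<n$ with the morphism of Lemma 2.1. The resulting map $\mathcal C_X\to\bigoplus_j\Omega_X^j[j]$ is an isomorphism on every cohomology sheaf.

(b)⇒(c) follows from (4), and (c)⇒(d) is immediate.

(d)⇒(a). Suppose $(n-1)!$ is not invertible. Then $\mathbb K$ has a residue field $\kappa$ of characteristic $p$, with $0<p\le n-1$. Take $X$ as in (d) for this $p$.

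Apply $R\mathrm{pr}_{1*}$ to (1) and use (4). This shows that $\mathcal C_X^\vee$, and hence $\mathcal C_X$, is a direct sum of shifted vector bundles. By flatness of $X$, the formation of $\mathcal C_X$ commutes with derived base change. So $\mathcal C_U$ is also such a direct sum, where $U\subset X_\kappa$ is the open set above for $S=\mathbb P^{n-1}_\kappa$ and $A=\mathcal O(1)$.

The HKR spectral sequence of $U$ therefore degenerates. Proposition 2.3(i) then forces $c^p=0$ in $H^p(U,\Omega^p_U)$. But the $p$th power of the hyperplane class in $H^p(S,\Omega^p_S)$ is nonzero, since $p\le n-1$. By facts 2 and 3, its pullback $c^p$ is nonzero. This is a contradiction. ∎

### Proof of Theorem C for odd $p$

Let $S\subset\mathbb P^{p+1}_k$ be the Fermat hypersurface of degree $p+2$. It is smooth of dimension $p$, and $\omega_S\cong\mathcal O_S$. Let $A=\mathcal O_S(1)$, with Hodge class $a$. The trace of $a^p\in H^p(S,\omega_S)$ is $\pm(p+2)$, which is nonzero in $k$.

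Take $X=\mathbb P(\mathcal O\oplus A^p)$. Fact 3 gives a map
$$\sigma:\Omega^p_X\to\rho^*\omega_S\cong\mathcal O_X .$$
On $U$, the class $\sigma(c^p)$ is the pullback of $a^p\in H^p(S,\omega_S)\cong H^p(S,\mathcal O_S)$. It is nonzero by fact 2. By Proposition 2.3(ii), applied on $U$, the section $\sigma$ is not in the image of the edge map
$$HH^p(X)=\operatorname{Hom}(\mathcal C_X,\mathcal O_X[p])\to H^0\Big(X,\bigwedge\nolimits^p\mathcal T_X\Big).$$
Hence (3) is strict for $i=p$. ∎

## 4. Torsion line bundles with nonzero top self-intersection

In this section $k$ is algebraically closed of characteristic $p$, and $q=p^e>1$. We write $c_1$ for Chern classes in integral Chow groups. Fix an ordinary elliptic curve $E$ over $k$.

**Proposition 4.1.** *For every $n\ge2$ there are a smooth projective variety $X$ of dimension $n$, a morphism $\pi:X\to E$, and a line bundle $L$ with $L^q\cong\mathcal O_X$, such that*
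$$\pi_*\big(c_1(L)^n\big)\in\operatorname{Pic}(E)$$
*has order exactly $q$. Moreover, $X$ has a smooth projective lift to $W(k)$.*

The construction is a version of the Godeaux–Serre construction, twisted over $E$. We omit pullbacks from the notation.

*Proof.* **Step 1: the ambient variety.** Since $E$ is ordinary, it has a line bundle $M$ of order exactly $q^n$. Put $M_j=M^{q^{n-j}}$ for $0\le j\le n$. Then $M_j$ has order $q^j$, and $M_{j+1}^q=M_j$. Fix a trivialization of $M_0$.

Let $Z=\operatorname{Proj}_E\operatorname{Sym}\big(\bigoplus_{j=0}^nM_j^{-1}\big)$ and $H=\mathcal O_Z(1)$. The homogeneous coordinates are sections $x_j\in\Gamma(Z,H\otimes M_j)$. Setting $x_{n+1}=0$, define
$$F_j=x_{j+1}^q+x_jx_0^{q-1}\in\Gamma(Z,H^q\otimes M_j),\qquad0\le j\le n .$$

The $F_j$ have no common zero. At a common zero with $x_0=0$, all coordinates would vanish. At one with $x_0\ne0$, the equations $F_n=0,\dots,F_0=0$ would give successively $x_n=0,\dots,x_0=0$.

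Let $Z'=E\times\mathbb P^{n-1}$ and $A=\mathcal O_E(3\cdot0_E)\boxtimes\mathcal O(1)$. Put
$$S=Z\times_EZ',\qquad \rho:Y=\operatorname{Proj}_S\operatorname{Sym}(H^q\oplus A^q)\to S .$$
Then $\dim Y=2n+1$. The homogeneous coordinates of $Y$ over $S$ are
$$u\in\Gamma(Y,\mathcal O_Y(1)\otimes H^{-q}),\qquad w\in\Gamma(Y,\mathcal O_Y(1)\otimes A^{-q}).$$
Put $L=H\otimes A^{-1}$. On $U=\{uw\ne0\}$, the section $w/u$ trivializes $L^q$.

**Step 2: a complete intersection contained in $U$.** Put $\ell=q+1$. Let $X\subset Y$ be the common zero scheme of
$$s_j=\lambda_ju^\ell F_j^\ell+uw^{\ell-1}\alpha_j+w^\ell\beta_j\in\Gamma\big(Y,\mathcal O_Y(\ell)\otimes M_j^\ell\big),\qquad0\le j\le n,$$
for general
$$\lambda_j\in k^\times,\qquad\alpha_j\in\Gamma\big(S,H^q\otimes A^{q(\ell-1)}\otimes M_j^\ell\big),\qquad\beta_j\in\Gamma\big(Z',A^{q\ell}\otimes M_j^\ell\big).$$
The last two line bundles are relatively very ample over $E$. Their direct images on $E$ are sums of line bundles of degree at least $3$, and their higher direct images vanish. So they are very ample on $S$ and $Z'$ respectively, and have $H^1=0$.

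On $\{w=0\}$ the $s_j$ have no common zero, by Step 1. On $\{u=0\}$ they have none either, because $n+1$ general very ample divisors on the $n$-fold $Z'$ do not meet. Thus $X\subset U$, and $L^q|_X$ is trivial.

The linear system in which $s_j$ moves separates points and tangent vectors of $U$. Indeed, the sections $uw^{\ell-1}\alpha$ define the map $U\to S$ followed by a projective embedding. Over a point of $S$ where $\alpha\beta\ne0$, the ratio $w\beta/(u\alpha)$ is a coordinate on the fibre $\mathbb G_m$. Bertini's theorems [Jo, §6], applied $n+1$ times on $U$, show that $X$ is smooth and irreducible of dimension $n$. It is projective because it is closed in $Y$.

**Step 3: the self-intersection.** Put
$$h=c_1(H),\quad a=c_1(A),\quad \xi=c_1(\mathcal O_Y(1)),\quad\chi_j=c_1(M_j),\quad\chi=\textstyle\sum_j\chi_j .$$
All products $\chi_i\chi_j$ vanish, since $E$ is a curve. The definition of the $M_j$ gives
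$$q^n\chi=0,\qquad q^{n-1}\chi=\chi_1 .$$
The projective bundle relations $\prod_j(h+\chi_j)=0$ and $(\xi-qh)(\xi-qa)=0$ give
$$h^{n+1}=-\chi h^n,\qquad(h-a)\,\rho_*(\xi^{i+1})=q^i(h^{i+1}-a^{i+1}).$$
Also $a^{n+1}=\chi a^n=0$, because $\dim Z'=n$.

The class of $X$ in $Y$ is
$$[X]=\ell^{n+1}\prod_j(\xi+\chi_j)=\ell^{n+1}(\xi^{n+1}+\chi\xi^n).$$
Using $\ell\equiv1\pmod q$, we obtain
$$(h-a)\,\rho_*[X]=\ell^{n+1}\Big(q^n(h^{n+1}-a^{n+1})+q^{n-1}\chi\,(h^n-a^n)\Big)=\chi_1h^n .$$
Since $\chi_1h^{n+1}=0$, it follows that
$$(h-a)^n\rho_*[X]=(-1)^{n-1}\chi_1h^na^{n-1}.$$
The class $h^na^{n-1}$ has degree one on the fibres $\mathbb P^n\times\mathbb P^{n-1}$ of $S\to E$. Therefore
$$\pi_*\big(c_1(L)^n\big)=(-1)^{n-1}\chi_1,$$
which has order exactly $q$.

**Step 4: lifting.** Take the Serre–Tate canonical lift of $E$ to $W(k)$. Its $p$-divisible group is $\mu_{p^\infty}\times\mathbb Q_p/\mathbb Z_p$ [Ka], so $M$ lifts to a line bundle of order $q^n$. All the data of Step 1 then lift. The $\lambda_j$ lift, and the $\alpha_j,\beta_j$ lift by the vanishing of $H^1$. The lifted equations define a projective $W(k)$-scheme. By the Jacobian criterion it is smooth along its special fibre $X$, and hence smooth everywhere by properness. ∎

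**Proposition 4.2.** *For $X$ and $L$ as in Proposition 4.1, the classes (5) satisfy*
$$c^{n-1}\theta\ne0\quad\text{in }H^{n-1}(X,\Omega^n_X).$$

*Proof.* Write $L$ as a difference of two very ample bundles and expand:
$$c_1(L)^{n-1}=\sum_i m_i[\Gamma_i].$$
Here $m_i\in\mathbb Z$, and each $\Gamma_i$ is a smooth irreducible complete intersection of general very ample divisors.

The map $\pi$ is nonconstant, since it sends the degree zero cycle $c_1(L)^n$ to a nonzero class. Each $\Gamma_i$ has positive intersection number with a fibre of $\pi$, so $\pi_i=\pi|_{\Gamma_i}$ is finite.

Choose a rational section $s$ of $L$ whose divisor contains no $\Gamma_i$, and put $f=s^q\in k(X)^\times$. Then $\theta=d\log f$. Define
$$g=\prod_i\operatorname{Nm}_{\pi_i}(f|_{\Gamma_i})^{m_i}\in k(E)^\times .$$
We have $\operatorname{div}g=qD$, where $D=\sum_i m_i\,\pi_{i*}\operatorname{div}(s|_{\Gamma_i})$ represents $\pi_*(c_1(L)^n)$. So $d\log g$ is a regular form on $E$. It is nonzero: otherwise $g$ would be a $p$th power, and $(q/p)D$ would be principal.

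Write $\int$ for the trace of Serre duality. Choose $v\in H^1(E,\mathcal O_E)$ with $\int_Ed\log g\cdot v\ne0$.

For a finite morphism of smooth curves, the trace on forms satisfies $\operatorname{Tr}(d\log\varphi)=d\log\operatorname{Nm}\varphi$. For a separable morphism this follows by summing over embeddings. For the relative Frobenius it says that the Cartier operator fixes logarithmic forms. Every finite morphism is a composite of these.

The Hodge Chern class of a smooth divisor is its cycle class. So the projection formula gives, up to an overall sign,
$$\int_Xc^{n-1}\theta\cdot\pi^*v=\sum_im_i\int_{\Gamma_i}\theta\cdot\pi_i^*v=\sum_im_i\int_E\operatorname{Tr}_{\pi_i}(\theta|_{\Gamma_i})\cdot v=\int_Ed\log g\cdot v\ne0 .\qquad∎$$

### Proof of Theorem B

Take $X$ and $L$ from Proposition 4.1 with $n=q+1$. By Proposition 2.3, the classes $c$ and $\theta$ survive to $E_q$, and $d_q\theta=\pm c^q$.

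By Proposition 4.2, the product $c^q\theta$ is nonzero in $E_2$. It lies in the row $j=n$, which receives no differentials by Lemma 2.1. So $c^q\theta$ is nonzero in the ring $E_q$. Hence $c^q\ne0$ in $E_q$, and $d_q\theta\ne0$.

The vanishing of $d_q$ in dimension at most $q$ is part of Lemma 2.1. ∎

## 5. Hochschild cohomology in characteristic two

It remains to prove Theorem C for $p=2$. We construct a smooth projective threefold $X$ for which the differential
$$d_2:H^0(X,\Omega^1_X\otimes\omega_X)\to H^2(X,\Omega^2_X\otimes\omega_X)\tag{6}$$
in the spectral sequence of $\mathcal C_X\otimes\omega_X$ is nonzero. This gives
$$\dim\mathbb H^{-1}(X,\mathcal C_X\otimes\omega_X)<\sum_jh^{j-1}(X,\Omega^j_X\otimes\omega_X).$$
By Serre duality, this is the strict form of (3) for $i=4$. If $X$ is disconnected, the strict inequality holds on one of its components.

The equations are modelled on the Bombieri–Mumford construction of Enriques surfaces as quotients by $\alpha_2$ [BM]. The formula in Step 2 is a Čech version of the calculation for $B\alpha_2$ in [ABM].

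**Step 1: the threefold.** Let $B$ be an elliptic curve and $N$ a very ample line bundle on $B$. Put $P=B\times\mathbb P^2$, with coordinates $x_0,x_1,x_2$ on $\mathbb P^2$. Consider the following rank two bundle on $P$ and its Frobenius pullback:
$$\mathcal V=N\boxtimes\mathcal T_{\mathbb P^2}=N(1)^{\oplus3}/N\cdot(x_0,x_1,x_2),\qquad F^*\mathcal V=N^2(2)^{\oplus3}/N^2\cdot(x_0^2,x_1^2,x_2^2).$$
Let $Y$ be the total space of $\mathcal V$, a smooth fivefold. Its tautological section is locally a triple $(y_0,y_1,y_2)$, defined modulo $(x_0,x_1,x_2)$. The expressions
$$w_0=x_1y_2+x_2y_1,\qquad w_1=x_0y_2+x_2y_0,\qquad w_2=x_0y_1+x_1y_0$$
are well defined sections of $N(2)$ on $Y$. They span the linear forms on each fibre of $Y\to P$. Put
$$\Lambda=\Gamma(P,N^2(2))+\sum_i\Gamma(B,N)\,w_i\ \subset\ \Gamma(Y,N^2(2)).$$
This space generates the first-order jets of $N^2(2)$ at every point of $Y$. The terms involving the $w_i$ give all derivatives along the fibre. The first summand gives the value and the remaining derivatives, since $N^2(2)$ is very ample on $P$.

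For $Q=(Q_0,Q_1,Q_2)\in\Lambda^3$, let $X\subset Y$ be the zero scheme of the section
$$(y_0^2+Q_0,\ y_1^2+Q_1,\ y_2^2+Q_2)$$
of $F^*\mathcal V$. At a given point of $Y$, vanishing with differential of rank less than two is a condition of codimension $2+4=6$ on $Q$. Since $\dim Y=5$, the scheme $X$ is smooth of dimension three for general $Q$.

Over $x_0\ne0$, normalize $x_0=1$ and $y_0=0$. The equations become $y_i^2+Q_i+x_i^2Q_0=0$ for $i=1,2$, where the $Q_i$ have degree at most one in $y$. The other charts are similar. So $\phi:X\to P$ is finite and flat of degree four, and $X$ is projective. Adjunction gives
$$\omega_X\cong\phi^*\big(\omega_P\otimes(\det\mathcal V)^{-1}\otimes\det F^*\mathcal V\big)\cong\phi^*(\omega_P\otimes\det\mathcal V)\cong\phi^*N^2 .$$

**Step 2: the differential.** Cover $X$ by the open sets $X_i=\{x_i\ne0\}$. Put
$$g_i=Q_i/x_i^2\in\Gamma(X_i,N^2),\qquad u_{ij}=y_i/x_i+y_j/x_j\in\Gamma(X_i\cap X_j,N).$$
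The $u_{ij}$ form a cocycle, and the equations of $X$ give $u_{ij}^2=g_i+g_j$. The transition functions of $N^2$ are squares. So the forms $dg_i$ glue to a section
$$\vartheta\in H^0(X,\Omega^1_X\otimes N^2)=H^0(X,\Omega^1_X\otimes\omega_X).$$

Fix a point $b\in B$. Choose an affine neighbourhood $B^\circ$ with a trivialization of $N$ and an étale coordinate $t$ vanishing at $b$. Let $X^\circ$ be the preimage of $B^\circ$. It suffices to show that $d_2\vartheta$ is nonzero on $X^\circ$, where the twist by $N^2$ is trivial.

There $\vartheta$ is represented locally by the Hochschild cycles $1\otimes g_i$. Their Čech differences are
$$1\otimes u_{ij}^2=\partial(1\otimes u_{ij}\otimes u_{ij}).$$
Since $u_{02}=u_{01}+u_{12}$, the Čech coboundary of the cochain $(1\otimes u_{ij}\otimes u_{ij})$ is
$$1\otimes u_{01}\otimes u_{12}+1\otimes u_{12}\otimes u_{01}.$$
Write $u_1=u_{01}$ and $u_2=u_{02}$. Then $d_2\vartheta|_{X^\circ}$ is represented by the form $du_{01}\wedge du_{12}=du_1\wedge du_2$ on the triple intersection. It now suffices to show that its product with $\vartheta$,
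$$[du_1\wedge du_2\wedge dg_0]\in H^2(X^\circ,\Omega^3_X),\tag{7}$$
is nonzero.

**Step 3: a trace computation.** We apply the trace $\phi_*\Omega^3_X\to\Omega^3_P$ to (7). Set $x_0=1$ and $y_0=0$, and put
$$R=\mathcal O(B^\circ)[x_1^{\pm1},x_2^{\pm1}],\qquad\nu=d\log x_1\wedge d\log x_2\wedge dt .$$
The triple intersection is the spectrum of $R[u_1,u_2]/(G_1,G_2)$, where $G_i=u_i^2+g_0+g_i$. Each $g_i$ has degree at most one in $u_1,u_2$. So this algebra is free over $R$, with basis $1,u_1,u_2,u_1u_2$. Let $\tau$ denote the coefficient of $u_1u_2$.

The functional $\tau$ is the Grothendieck residue for $(G_1,G_2)$. Indeed, the residue is characterized by sending the Bézoutian to $1$ when applied in the second set of variables $u'$. Here the Bézoutian is $u_1'u_2'$ plus terms of degree at most one in $u'$.

On $\operatorname{Spec}R[u_1,u_2]$ we have $dG_i=dg_0+dg_i$. Hence
$$dG_1\wedge dG_2\wedge du_1\wedge du_2\wedge dg_0=J\,du_1\wedge du_2\wedge\nu,\qquad J=\det\big(x_1\partial_{x_1}g_i,\ x_2\partial_{x_2}g_i,\ \partial_tg_i\big)_{i=0,1,2},$$
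where the derivatives are taken with $u_1,u_2$ fixed. By the residue formula for the trace [Ha, III.9], the trace of (7) is represented by $\tau(J)\,\nu$.

The Čech description of $H^2(\mathbb P^2,\omega_{\mathbb P^2})$ identifies this class in $H^2(B^\circ\times\mathbb P^2,\Omega^3_P)\cong\mathcal O(B^\circ)\,dt$ with the constant term of $\tau(J)$ as a Laurent polynomial in $x_1,x_2$. Let $\Phi(Q)\in k$ be the value of that constant term at $b$.

This formula defines a polynomial function $\Phi$ on all of $\Lambda^3$, whether or not $X$ is smooth. It depends only on $Q$ modulo $t^2$ at $b$. Since $N$ and $N^2$ are very ample, we can choose $Q$ with
$$(Q_0,Q_1,Q_2)\equiv(t\,x_1x_2,\ w_1,\ w_2)\pmod{t^2}$$
at $b$. Then, modulo $t^2$,
$$g_0=t\,x_1x_2,\qquad g_1=\frac{x_2u_2}{x_1^2},\qquad g_2=\frac{x_1u_1}{x_2^2}.$$
At $b$ we obtain
$$J=\det\begin{pmatrix}0&0&x_1x_2\\0&g_1&0\\g_2&0&0\end{pmatrix}=u_1u_2 ,$$
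so $\Phi(Q)=1$. Thus $\Phi$ is not the zero polynomial.

For general $Q$, therefore, $X$ is smooth and $\Phi(Q)\ne0$. The class (7) is then nonzero, and so is the differential (6). This completes the proof of Theorem C. ∎
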